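\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bK}{\mathbf K}
\newcommand{\y}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tRe}{\operatorname{Re}}

\begin{document}
\title{The large sieve for exceptional newforms of varying level}
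\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1982, Deshouillers and Iwaniec proved a large sieve inequality for the exceptional spectrum, averaged over levels of size $Q$, and conjectured a stronger one. For arbitrary coefficients, the known bounds give no gain in the exceptional parameter once the length $N$ reaches $Q$. We prove the conjectured bound for newforms throughout the range $N\le Q^2$, with a logarithmic loss. If oldforms are included, the conjecture implies Selberg's eigenvalue conjecture. Our result holds for any fixed central character that is trivial at infinity, and over every number field whose Dedekind zeta function has no zero in $(0,1)$.

The proof uses no trace formula. It rests on an exact orthogonality relation, with positive weights, between newforms of different levels.
\end{abstract}

\maketitle

\section{Introduction}

Moments of $L$-functions often lead, through the Kuznetsov formula, to sums over Maass forms whose level varies. The quality of the final estimate then depends on the exceptional forms, whose Laplace eigenvalue is $\frac14-\theta_f^2$ with $\theta_f>0$. Selberg \cite{Se} conjectured that there are none and proved that $\theta_f\le\frac14$. Kim and Sarnak \cite{KS} improved this to $\theta_f\le\frac7{64}$. A recent example is the asymptotic formula of Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} for the sixth moment of Dirichlet $L$-functions at the central point. Their treatment of the unbalanced sums succeeds only because $\frac7{64}<\frac17$.

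In such problems one uses weighted large sieve inequalities as a substitute for Selberg's conjecture. Let $\mathcal B(q)$ be an orthonormal basis of exceptional cusp forms in $L^2(\Gamma_0(q)\backslash\mathbb H)$, and write
$$
f(x+iy)=\sqrt y\sum_{n\ne0}\rho_f(n)K_{\theta_f}(2\pi|n|y)e^{2\pi inx}.
$$
Let $q\sim Q$ mean $Q\le q<2Q$. Deshouillers and Iwaniec \cite[Theorem 6]{DI} proved that
\begin{equation}\label{eq:DI}
\sum_{q\sim Q}\sum_{f\in\mathcal B(q)}X^{4\theta_f}\Big|\sum_{n\le N}a_n\rho_f(n)\Big|^2
\ll (QN)^\varepsilon(Q+N+NX)\|a\|^2 .
\end{equation}
For constant coefficients they replaced $NX$ by $\sqrt N X$ \cite[Theorem 7]{DI}, and they conjectured that this can be done for all coefficients.

Stronger forms of \eqref{eq:DI} are known for several special sequences. Watt treated divisor-type coefficients \cite{W1}, and he developed the theory over $\Q(i)$ in \cite{W2}. Pascadi \cite{P1,P2} treated exponential phases and other sequences with sparse Fourier transform. For arbitrary coefficients, Blomer and Pascadi \cite{BP} have obtained new bounds at a single level. On average over levels, Lichtman \cite{Li} showed that the weight $X^{4\theta_f}$ costs nothing when
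$$
X^2\ll\max\big(1,\min\big((Q/N)^{32/7},\,Q^2/N\big)\big),
$$
as recorded in \cite[\S1.1]{P1}. This is the conjectured range if $N\le Q^{18/25}$. At $N=Q$ it allows only $X\ll1$.

There is a reason for the exponent $18/25$, similar to an observation in \cite[\S2.1]{P1}. Suppose that $f$ is an exceptional newform of fixed level $q_0$. It occurs as an oldform at every multiple of $q_0$. With $a_n=\overline{\rho_f(n)}$, it contributes $\gg_f X^{4\theta_f}N\|a\|^2$ to \eqref{eq:DI}. The conjecture with $N=Q^\alpha\le Q$ and $X=Q/\sqrt N$ would therefore give $\theta_f\le(1-\alpha)/(4-2\alpha)$. This is $\frac7{64}$ at $\alpha=\frac{18}{25}$, and it is Selberg's conjecture at $\alpha=1$.

We show that oldforms are the only obstruction. Let $\mathcal B^*(q)$ be the set of $L^2$-normalized exceptional newforms of level $q$, and put
$$
\cL:=\log(4Q)\log\log(4Q).
$$

\begin{cor}\label{cor:main}
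Let $Q,N,X\ge1$. For all complex numbers $a_n$,
\begin{equation}\label{eq:main}
\sum_{q\sim Q}\sum_{f\in\mathcal B^*(q)}X^{4\theta_f}\Big|\sum_{n\le N}a_n\rho_f(n)\Big|^2
\ll\Big(Q+\frac{NX^2}{Q}\Big)\cL\,\|a\|^2 .
\end{equation}
If $N\le Q^2$, the left-hand side is also $\ll(Q+\sqrt NX)\cL\|a\|^2$. The implied constants are absolute.
\end{cor}

Thus newforms satisfy the conjectured bound for all $N\le Q^2$, without the term $N$ and with $\cL$ in place of $(QN)^\varepsilon$. At $N=Q$ we may take $X=\sqrt Q$. The corollary comes from a theorem over number fields, which is stated in \S\ref{sec:fields}. In \S\ref{sec:kloo} we apply it to averages of Kloosterman sums of the kind that occur in \cite{CLMR}.

We should be clear about what is not proved here. We obtain no new bound for an individual $\theta_f$. Nor do we obtain the natural sequel to \cite{CLMR}, an asymptotic formula for the eighth moment at the central point. The unbalanced sums in that problem appear to need more than a large sieve inequality.

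\subsection{Outline of the proof}

We follow Duke and Kowalski \cite{DK} in passing to the dual inequality, whose matrix entries are sums of Rankin--Selberg coefficients. Let $f,f'$ be newforms of levels $q,q'\sim Q$, and ignore for the moment the primes dividing $qq'$. Write $\xi$ for the completed zeta function. Then
$$
\Lambda(s)=\xi(2s)(qq')^s\sum_n\frac{\rho_f(n)\overline{\rho_{f'}(n)}}{n^s}
\int_0^\infty K_{\theta_f}(2\pi y)K_{\theta_{f'}}(2\pi y)\,y^s\frac{dy}y
$$
satisfies $\Lambda(s)=\Lambda(1-s)$, and it is entire unless $f=f'$. If $h(1-s)=-h(s)$, the integral of $\Lambda h$ along a vertical line therefore vanishes for $f\ne f'$. In other words,
\begin{equation}\label{eq:sketch}
\sum_n\rho_f(n)\overline{\rho_{f'}(n)}\int_0^\infty K_{\theta_f}(2\pi y)K_{\theta_{f'}}(2\pi y)\,
V\Big(\frac n{qq'y}\Big)\frac{dy}y=0,
\end{equation}
where $V$ has Mellin transform $\xi(2s)h(s)$.

The function $h$ changes sign at $s=\frac12$, so one expects $V$ to change sign too. But $\xi(2s)$ has a simple pole at the same point, and because of this $h$ can be chosen so that $V$ is \emph{positive}. If $qq'$ could be replaced by $Q^2$, then \eqref{eq:sketch} would say that the functions
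$$
(n,y)\longmapsto\rho_f(n)K_{\theta_f}(2\pi y)
$$
are exactly orthogonal for a positive measure, whose density is $\gg1$ when $y\ge n/Q^2$. We could then discard everything except $n\le N$ and $y\asymp N/Q^2$. There $K_{\theta_f}(2\pi y)\gg(Q^2/N)^{\theta_f}$, which is the conjectured weight.

Two difficulties remain. First, the Euler factors at primes dividing $qq'$ are not of the shape displayed above, and the conductor drops when $(q,q')>1$. We repair both defects by multiplying $\Lambda$ by an explicit Dirichlet polynomial. This preserves the functional equation and makes every coefficient a positive semidefinite matrix in $(f,f')$. It is also the source of the factor $\cL$. Second, $qq'$ is not constant. We restrict $\log q$ to a short interval of fixed length, and show that the resulting error is at most half of the norm being estimated.

A self-dual functional equation also underlies the large sieve inequalities of Heath-Brown \cite{HB} for real characters and of Young \cite{Y} for self-dual Eisenstein series. Both are proved by recursion. A positivity argument for real characters, related in spirit to ours, appears in the recent preprint \cite{QLS}.

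\section{Newforms over number fields}\label{sec:fields}

Let $F$ be a number field with adele ring $\A$ and absolute discriminant $D$. Let $G=\mathrm{GL}_2$, with centre $Z$, and put $a(y)=\operatorname{diag}(y,1)$. We write $|\fn|$ for the norm of a fractional ideal, and for integral $\fn$ we put
$$
\ind(\fn):=|\fn|\prod_{\fp\mid\fn}(1+|\fp|^{-1}).
$$
At an archimedean place $v$, let $d_v=[F_v:\R]$, and let $|\cdot|_v$ be the $d_v$-th power of the usual absolute value.

Fix a Hecke character $\omega$ that is trivial on $F_\infty^\times$, and let $\pi$ be a cuspidal automorphic representation of $G(\A)$ with central character $\omega$. We say that $\pi$ has \emph{weight zero} if each archimedean $\pi_v$ has a non-zero vector fixed by $\mathrm{SO}(2)$ or $\mathrm U(2)$, according as $v$ is real or complex. Then $\pi_v$ is induced from $(|\cdot|_v^{\nu_v},|\cdot|_v^{-\nu_v})$ with $\nu_v\in i\R\cup(0,\frac12)$, up to a twist by the sign character when $v$ is real. We define
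$$
\theta_\pi:=\max_{v\mid\infty}\tRe\nu_v,\qquad
\cK_\pi(\y):=\prod_{v\mid\infty}K_{d_v\nu_v}\big(2\pi d_v\,y_v^{1/d_v}\big),
$$
where $\y=(y_v)_{v\mid\infty}$ has positive entries. The function $\cK_\pi$ is real-valued.

Write $L(s,\pi)=\sum_\fn\lambda_\pi(\fn)|\fn|^{-s}$, and set $\lambda_\pi(\fn)=0$ for non-integral $\fn$. Let $\delta$ be a finite idele generating the different. We scale the newform $\phi_\pi\in\pi$ so that its Whittaker function, for the standard additive character, satisfies
\begin{equation}\label{eq:W}
W_\pi(a(\delta^{-1}y))=|y|^{1/2}\lambda_\pi((y))\,\cK_\pi\big((|y_v|_v)_{v\mid\infty}\big)
\end{equation}
for all ideles $y$ that are positive at the real places. Give $[G]=Z(\A)G(F)\backslash G(\A)$ its invariant probability measure. If $\mathfrak c_\pi$ is the conductor of $\pi$, put
$$
\rho_\pi(\fn):=\frac{\lambda_\pi(\fn)}{\ind(\mathfrak c_\pi)^{1/2}\|\phi_\pi\|}.
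$$
When $F=\Q$ and $\omega=1$, this is $\rho_f(n)$ times a factor that is independent of $n$ and has modulus $\sqrt{\pi/3}$.

For an integral ideal $\fr$ and $Q,T\ge1$, let $\cF$ be the finite set of all $\pi$ of weight zero and central character $\omega$ such that
$$
\max_{v\mid\infty}|\nu_v|\le T,\qquad \mathfrak c_\pi=\fr\fq_\pi\quad\text{with $\fq_\pi$ integral and }|\fq_\pi|\sim Q.
$$
No coprimality or squarefreeness condition is imposed.

\begin{thm}\label{thm:main}
Suppose that $\zeta_F(\sigma)\ne0$ for $0<\sigma<1$. Then for all $N,Y\ge1$ and all complex numbers $a_\fn$,
$$
\sum_{\pi\in\cF}Y^{2\theta_\pi}\Big|\sum_{|\fn|\le N}a_\fn\rho_\pi(\fn)\Big|^2
\ll\Big(Q+\frac{NY}{|\fr|Q}\Big)\cL\,\|a\|^2 .
$$
The implied constant depends only on $F$ and $T$.
\end{thm}

\begin{rem}
The hypothesis holds for $\Q$ and $\Q(i)$, since $(1-2^{1-\sigma})\zeta(\sigma)$ and $L(\sigma,\chi_{-4})$ are alternating series with decreasing terms. It is used only in \S\ref{sec:weight}, but our method does need it: the Mellin transform of a positive function has no real zero in its strip of convergence. Note also that $\cF$ includes the representations with $\theta_\pi=0$.
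\end{rem}

To obtain \eqref{eq:main}, take $F=\Q$, $\omega=1$, $\fr=(1)$, $T=1$ and $Y=X^2$. For the second assertion of Corollary \ref{cor:main}, put $X_0=Q/\sqrt N\ge1$. If $X\le X_0$, it follows at once from \eqref{eq:main}. If $X>X_0$, Selberg's bound gives $X^{4\theta_f}\le(X/X_0)X_0^{4\theta_f}$, and we apply \eqref{eq:main} at $X_0$.

\section*{Notation and conventions}

In \S\S\ref{sec:prelim}--\ref{sec:orth} the hypotheses of Theorem \ref{thm:main} are in force, and implied constants depend at most on $F$ and $T$ unless otherwise indicated. We write $|\y|=\prod_vy_v$ and $d^\times\y=\prod_vdy_v/y_v$. The completed Dedekind zeta function is $\xi_F(s)=\xi_F(1-s)$.

A \emph{kernel} on $\cG\subseteq\cF$ is a function $A(\pi,\pi')$ on $\cG\times\cG$. Kernels are multiplied entry by entry, and $1$ denotes the constant kernel. We write $A\succeq B$ if the matrix $A-B$ is positive semidefinite. By Schur's product theorem,
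\begin{equation}\label{eq:schur}
A_1\succeq B_1\succeq0\quad\text{and}\quad A_2\succeq B_2\succeq0\quad\Longrightarrow\quad A_1A_2\succeq B_1B_2\succeq0 .
\end{equation}
For Laurent series whose coefficients are kernels, $\succeq$ is meant coefficient by coefficient, and \eqref{eq:schur} remains true. All our Laurent series have only finitely many terms of negative degree.

\section{Preliminary setup}\label{sec:prelim}

\subsection{Standard lemmas}

Let $\fp$ be a prime ideal, with norm $p$ and uniformizer $\varpi$. Put $\bK_\fp=G(\mathcal O_\fp)$. For $f\ge1$, let $\bK_0(\fp^f)$ be the subgroup whose bottom row $(c,d)$ has $c\in\fp^f$. Its index in $\bK_\fp$ is $\ind(\fp^f)$. Let $\bK_1(\fp^f)$ be the subgroup where also $d\in1+\fp^f$. For $f=0$ both groups are $\bK_\fp$.

The first lemma is the theory of newvectors \cite{Ca}.

\begin{lem}\label{lem:new}
The Whittaker function $W_\pi$ is a product of local factors. If $\fp^f\,\|\,\mathfrak c_\pi$, the factor at $\fp$ is $g\mapsto W(a(\delta_\fp)g)$, where $W$ has the following properties.
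\begin{enumerate}
\item If $y$ has valuation $j$, then $W(a(y))=p^{-j/2}\lambda_\pi(\fp^j)$.
\item The function $W$ is right invariant under $\bK_1(\fp^f)$. If $f\ge1$, it transforms under $\bK_0(\fp^f)$ by $\omega_\fp(d)$.
\item If $f\ge1$, the average of the right translates of $W$ over $\bK_1(\fp^{f-1})$ is zero.
\end{enumerate}
\end{lem}

Let $\mathcal N$ be the upper triangular unipotent subgroup and $\bK$ the standard maximal compact subgroup of $G(\A)$. Define $H(zna(y)\kappa)=|y|$ for $z\in Z(\A)$, $n\in\mathcal N(\A)$ and $\kappa\in\bK$. Let $E^*(g,s)$ be $\xi_F(2s)$ times the Eisenstein series formed from $H(g)^s$. On $Z\mathcal N\backslash G$, locally and globally, we use the right invariant measure $|y|^{-1}d^\times y\,d\kappa$. The groups $\bK_v$ and $\mathcal O_\fp^\times$ have volume one.

The next lemma is the Rankin--Selberg method (see \cite[\S19]{Ja} or \cite[\S\S3.7--3.8]{Bu}).

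\begin{lem}\label{lem:RS}
For $\pi,\pi'\in\cF$ and $b\in G(\A)$, put
$$
\mathcal I(s)=\int_{[G]}\phi_\pi(g)\overline{\phi_{\pi'}(g)}E^*(gb,s)\,dg .
$$
Then $\mathcal I(s)=\mathcal I(1-s)$, and $s(1-s)\mathcal I(s)$ is entire and polynomially bounded in vertical strips. The residue at $s=1$ is $c_1\langle\phi_\pi,\phi_{\pi'}\rangle$. For $\tRe s>1$,
$$
\mathcal I(s)=c_2\,\xi_F(2s)\int_{Z(\A)\mathcal N(\A)\backslash G(\A)}W_\pi(g)\overline{W_{\pi'}(g)}H(gb)^s\,dg,
$$
and this integral converges absolutely. The constants $c_1,c_2>0$ depend only on $F$.
\end{lem}

We also need two lower bounds for Bessel functions.

\begin{lem}\label{lem:bessel}
We have $K_\mu(x)\gg x^{-\mu}$ for $0\le\mu\le1$ and $0<x\le20$. Moreover, there is $y_0\ge1$, depending only on $T$, such that for $\pi\in\cF$ the factor of $\cK_\pi(\y)$ at $v$ is positive and $\gg1$ when $y_0\le y_v\le2y_0$.
\end{lem}

\begin{proof}
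For the first claim, restrict the integral
$$
K_\mu(x)=\frac12\int_0^\infty e^{-x(t+1/t)/2}\,t^{\mu}\frac{dt}t
$$
to $20/x\le t\le40/x$. The second follows from the asymptotic $K_\nu(x)\sim\sqrt{\pi/(2x)}\,e^{-x}$ as $x\to\infty$, which is uniform for bounded $\nu$.
\end{proof}

\subsection{Dissection}\label{sec:dissect}

Let $\eta>0$ be a small constant depending only on $F$, to be fixed in \S\ref{sec:orth}. We divide $\cF$ into $O(1)$ sets $\cG$, each with the following properties.
\begin{enumerate}
\item[(a)] At each real place, all members of $\cG$ carry the same sign twist.
\item[(b)] For some $Q_1\sim Q$, we have $Q_1\le|\fq_\pi|<e^\eta Q_1$ for all $\pi\in\cG$.
\item[(c)] Either $\theta_\pi=0$ for all $\pi\in\cG$, or there is a place $v_0$ with $\nu_{v_0}=\theta_\pi>0$ for all $\pi\in\cG$.
\end{enumerate}
We fix one such set. The proof consists of three propositions. The first supplies the positive weight.

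\begin{prop}\label{prop:weight}
There is a function $k(s)=k(1-s)$, holomorphic for $-\frac12<\tRe s<\frac32$ and rapidly decreasing in closed substrips, such that $k(1)>0$ and
$$
U_0(u):=\frac1{2\pi i}\int_{(5/4)}(2s-1)\xi_F(2s)k(s)e^{-su}\,ds
$$
is positive and decreasing on $\R$. Moreover $|U_0'|,|U_0''|\le CU_0$ for some $C\ge1$. Both $k$ and $C$ depend only on $F$.
\end{prop}

The second supplies a Rankin--Selberg series with positive semidefinite coefficients.

\begin{prop}\label{prop:series}
There are kernels $A_\fn$ on $\cG$, indexed by fractional ideals, such that
\begin{equation}\label{eq:dominate}
A_\fn\succeq\big(\rho_\pi(\fn)\overline{\rho_{\pi'}(\fn)}\big)_{\pi,\pi'}
\end{equation}
and the following holds. For $\pi,\pi'\in\cG$, the sum and the integral in
\begin{equation}\label{eq:Lambda}
\Lambda(s;\pi,\pi'):=\xi_F(2s)\big(D|\fr\fq_\pi\fq_{\pi'}|\big)^s\sum_\fn\frac{A_\fn(\pi,\pi')}{|\fn|^s}
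\int\cK_\pi(\y)\cK_{\pi'}(\y)|\y|^s\,d^\times\y
\end{equation}
converge absolutely for $\tRe s>1$. The function $s(1-s)\Lambda(s;\pi,\pi')$ is entire, polynomially bounded in vertical strips, and invariant under $s\mapsto1-s$. The residue of $\Lambda$ at $s=1$ is $\one_{\pi=\pi'}\,r_\pi$, where $0<r_\pi\ll Q\cL$.
\end{prop}

From these two we shall deduce a strengthened dual form of the theorem.

\begin{prop}\label{prop:dual}
For all $L\ge1$ and all complex numbers $c_\pi$,
$$
\sum_\fn\ \int_{|\y|\ge|\fn|/(L|\fr|Q^2)}\Big|\sum_{\pi\in\cG}c_\pi\rho_\pi(\fn)\cK_\pi(\y)\Big|^2d^\times\y\ll LQ\cL\,\|c\|^2 .
$$
\end{prop}

The three propositions are proved in \S\ref{sec:weight}, \S\ref{sec:series} and \S\ref{sec:orth} respectively.

\section{Proof of Theorem \ref{thm:main}}

We assume Proposition \ref{prop:dual}. It suffices to bound the contribution of $\cG$. Let $\Omega$ be the box on which $y_0\le y_v\le2y_0$ for every $v$, except that in the second case of (c) we require $1/Y\le y_{v_0}\le2/Y$ at $v_0$. This box has measure $\asymp1$, and $|\y|\ge1/Y$ on it. By Lemma \ref{lem:bessel},
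$$
m_\pi:=\int_\Omega\cK_\pi(\y)\,d^\times\y\gg Y^{\theta_\pi}\qquad(\pi\in\cG).
$$
Take $L=1+NY/(|\fr|Q^2)$. For $|\fn|\le N$, the region of integration in Proposition \ref{prop:dual} then contains $\Omega$. The Cauchy--Schwarz inequality on $\Omega$ gives
$$
\sum_{|\fn|\le N}\Big|\sum_{\pi\in\cG}c_\pi m_\pi\rho_\pi(\fn)\Big|^2\ll LQ\cL\,\|c\|^2 .
$$
A matrix and its transpose have the same operator norm, so
$$
\sum_{\pi\in\cG}m_\pi^2\Big|\sum_{|\fn|\le N}a_\fn\rho_\pi(\fn)\Big|^2\ll\Big(Q+\frac{NY}{|\fr|Q}\Big)\cL\,\|a\|^2 .
$$
Since $m_\pi^2\gg Y^{2\theta_\pi}$, the theorem follows. \qed

\section{The weight function}\label{sec:weight}

Here we prove Proposition \ref{prop:weight}. The function
$$
\Xi(s):=s(2s-1)\xi_F(2s)
$$
is entire, decreases rapidly in vertical strips, and satisfies $\Xi(s)=\Xi(\frac12-s)$. It is positive for real $s\ge\frac12$, and hence for $s\le0$. By hypothesis it has no zero in $(0,\frac12)$. Thus $\Xi$ is positive on all of $\R$. Fourier inversion and a shift of contour give
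$$
\Xi(s)=\int_\R\Phi(w)e^{sw}\,dw,
$$
where $\Phi$ is real and $\Phi(w)\ll_Be^{-B|w|}$ for every $B>0$.

The function $\Phi$ need not be positive, so we smooth it. For a large constant $M\ge1$, put
$$
g(u):=\exp\Big(-\frac u2-\sqrt{M^2+u^2}\Big),\qquad k(s):=\int_\R g(u)e^{su}\,du .
$$
The integral converges for $|\tRe s-\frac12|<1$, and $k(1)>0$. We have $k(s)=k(1-s)$ because $e^{u/2}g(u)$ is even. Also $g^{(j)}\ll_jg$, so integration by parts shows that $k$ decreases rapidly.

Let $\sigma(u)=-g'(u)/g(u)$. Then $-\frac12<\sigma(u)<\frac32$ and $0<\sigma'(u)\le1/M$. By Taylor's theorem,
$$
\frac{g(u-w)}{g(u)}=e^{\sigma(u)w-\vartheta}\qquad\text{with}\quad0\le\vartheta\le\frac{w^2}{2M}.
$$
Multiplying by $\Phi(w)$ and integrating, we find that
$$
\frac{(\Phi*g)(u)}{g(u)}=\Xi(\sigma(u))+O\Big(\frac1M\Big)
$$
uniformly in $u$. Now $\Xi$ has a positive minimum on $[-\frac12,\frac32]$. We may therefore fix $M$ so large that $\Phi*g$ is positive and $\asymp g$. We also have $(\Phi*g)'=\Phi*g'\ll g$.

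For $0<\tRe s<\frac32$, Fubini's theorem gives
$$
\int_\R e^{su}\int_u^\infty(\Phi*g)(w)\,dw\,du=\frac{\Xi(s)k(s)}s=(2s-1)\xi_F(2s)k(s).
$$
Hence $U_0(u)=\int_u^\infty(\Phi*g)(w)\,dw$, which is positive and decreasing. Finally,
$$
|U_0'(u)|+|U_0''(u)|\ll g(u)\ll\int_u^{u+1}g(w)\,dw\ll U_0(u).
$$
This proves the proposition. \qed

\section{The Rankin--Selberg series}\label{sec:series}

\subsection{The local integrals}

Fix a prime $\fp$ of norm $p$, and write $t=p^{-s}$. For $\pi,\pi'\in\cG$, let $W,W'$ be the local functions of Lemma \ref{lem:new}. Let $e,e'$ be the exponents of $\fp$ in $\fq_\pi,\fq_{\pi'}$, and let $f$ be the larger of its exponents in the conductors $\fr\fq_\pi,\fr\fq_{\pi'}$. Define
$$
R_\fp:=\sum_{j\ge0}\lambda_\pi(\fp^j)\overline{\lambda_{\pi'}(\fp^j)}\,t^j,\qquad
I_j:=\int_{Z\mathcal N\backslash G(F_\fp)}W(g)\overline{W'(g)}H_j(g)^s\,dg,
$$
where $H_j(g)=H(g\,a(\varpi^{-j}))$, and put
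$$
J_\fp:=\ind(\fp^f)\,t^fI_f .
$$
The integrals converge absolutely for $\tRe s>1$, by Lemma \ref{lem:RS}. Since $W(a(y)\kappa)$ vanishes for large $|y|$, uniformly in $\kappa\in\bK_\fp$, they are Laurent series in $t$. We regard $R_\fp$ and $J_\fp$ as Laurent series whose coefficients are kernels on $\cG$. Clearly $R_\fp\succeq0$.

\begin{lem}\label{lem:local}
We have $J_\fp\succeq(1-t^2\one_{e\ne e'})R_\fp$.
\end{lem}

\begin{proof}
The product $W\overline{W'}$ is right invariant under $\bK_0(\fp^f)$, since $\pi$ and $\pi'$ have the same central character. Write $g=a(y)\kappa$, where $\kappa\in\bK_\fp$ has bottom row $(c,d)$. Then
\begin{equation}\label{eq:H}
H_j(g)=\frac{p^j|y|}{\max(p^j|c|,|d|)^2}.
\end{equation}
In particular $H_f(g)=p^f|y|$ when $\kappa\in\bK_0(\fp^f)$. By Lemma \ref{lem:new}(1), these $\kappa$ contribute exactly $R_\fp$ to $J_\fp$.

Consider first a block of $\cG\times\cG$ on which $e=e'$ has a given value. There $f$ is constant. Each coefficient of the contribution from $\kappa\notin\bK_0(\fp^f)$ is the integral of $W\overline{W'}$ against a positive measure that does not depend on $\pi$ or $\pi'$. Hence $J_\fp-R_\fp\succeq0$ on this block.

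Now let $e\ne e'$, say $e>e'$. Then $f\ge1$, and both $H_{f-1}$ and $W'$ are right invariant under $\bK_1(\fp^{f-1})$. By Lemma \ref{lem:new}(3), we have $I_{f-1}=0$. On the other hand, \eqref{eq:H} shows that $H_{f-1}(g)=pH_f(g)$ if $\kappa\notin\bK_0(\fp^f)$, and that $H_{f-1}(g)=p^{-1}H_f(g)$ if $\kappa\in\bK_0(\fp^f)$. Therefore
$$
H_f(g)^s-tH_{f-1}(g)^s=(1-t^2)H_f(g)^s\,\one_{\kappa\in\bK_0(\fp^f)} .
$$
Integrating against $W\overline{W'}$ gives $J_\fp=(1-t^2)R_\fp$ for this pair.

Thus $J_\fp-(1-t^2\one_{e\ne e'})R_\fp$ is block diagonal, and its blocks are positive semidefinite.
\end{proof}

\subsection{Restoring positivity}

The kernel $-\one_{e\ne e'}$ is not positive semidefinite in general, so $J_\fp$ has to be corrected. Put $m=\min(e,e')$ and $w=pt^2=p^{1-2s}$, and define
$$
B_\fp:=\sum_{j=0}^mw^j+\frac{\one_{e=e'}}{p(p-1)}\big(w^{-1}+w^{m+1}\big).
$$
The map $s\mapsto1-s$ sends $w$ to $1/w$, and $p^{ms}=p^{m/2}w^{-m/2}$. Hence
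\begin{equation}\label{eq:sym}
p^{ms}B_\fp\quad\text{is invariant under }s\mapsto1-s .
\end{equation}

\begin{lem}\label{lem:positive}
We have $B_\fp J_\fp\succeq R_\fp$.
\end{lem}

\begin{proof}
Put $u_j=\one_{e\ge j}$ and $z_j=\one_{e=j}$, and define $u_j',z_j'$ in the same way from $e'$. Then
$$
B_\fp=\sum_{j\ge0}u_ju_j'w^j+\sum_{j\ge0}\frac{z_jz_j'}{p(p-1)}\big(w^{-1}+w^{j+1}\big)\succeq0 .
$$
By Lemma \ref{lem:local} and \eqref{eq:schur}, it is enough to prove that $(1-t^2\one_{e\ne e'})B_\fp\succeq1$. Multiplying out, we obtain
$$
(1-t^2\one_{e\ne e'})B_\fp=1+\frac{\one_{e=e'}}{p(p-1)}w^{-1}+\sum_{j\ge0}p^jC_j\,t^{2j+2},
$$
where
$$
C_j=p\,u_{j+1}u_{j+1}'-u_ju_j'\one_{e\ne e'}+\frac{z_jz_j'}{p-1}.
$$
Now $u_j=z_j+u_{j+1}$ and $u_ju_j'\one_{e\ne e'}=u_ju_j'-\sum_{i\ge j}z_iz_i'$. Substituting these gives
$$
C_j=\frac{\big((p-1)u_{j+1}-z_j\big)\big((p-1)u_{j+1}'-z_j'\big)}{p-1}+\sum_{i>j}z_iz_i'\succeq0 .
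$$
Since also $\one_{e=e'}\succeq0$, the lemma follows.
\end{proof}

We use this correction only when $p<2Q$. For $p\ge2Q$ we redefine $B_\fp:=1$. Such primes have $e=e'=0$ throughout $\cG$, so \eqref{eq:sym} is trivial and Lemma \ref{lem:positive} remains true by Lemma \ref{lem:local}.

\subsection{Proof of Proposition \ref{prop:series}}

Let $\mathfrak d$ be the greatest common divisor of $\fq_\pi$ and $\fq_{\pi'}$. Then $\fm=\fr\fq_\pi\fq_{\pi'}\mathfrak d^{-1}$ is the least common multiple of the two conductors. Let $\mu$ be a finite idele generating $\fm$, and take $b=a(\mu^{-1})$ in Lemma \ref{lem:RS}.

The unfolded integral is a product of local integrals. By property (a), the archimedean part of $W_\pi\overline{W_{\pi'}}$ is right invariant under $\bK_\infty$, so its integral is determined by \eqref{eq:W}. At $\fp$, the substitution $y\mapsto\delta_\fp^{-1}y$ gives $|\delta_\fp|^{1-s}I_f$. For $\tRe s>1$ we conclude that
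$$
\mathcal I(s)=c_3\,\xi_F(2s)\frac{(D|\fm|)^s}{\ind(\fm)}\prod_\fp J_\fp\cdot\int\cK_\pi(\y)\cK_{\pi'}(\y)|\y|^s\,d^\times\y,
$$
where $c_3>0$ depends only on $F$.

Put $n_\pi=\ind(\mathfrak c_\pi)^{1/2}\|\phi_\pi\|$. For $\fn=\prod_\fp\fp^{j_\fp}$, define
$$
A_\fn(\pi,\pi'):=\frac1{n_\pi n_{\pi'}}\prod_\fp\big(\text{coefficient of }t^{j_\fp}\text{ in }B_\fp J_\fp\big).
$$
All but finitely many factors equal $1$, because $B_\fp J_\fp=R_\fp$ for almost all $\fp$. Lemma \ref{lem:positive} and \eqref{eq:schur} give \eqref{eq:dominate}. The absolute convergence in \eqref{eq:Lambda} follows from that in Lemma \ref{lem:RS}, since $\prod_\fp B_\fp$ is a finite sum. With this choice of $A_\fn$,
$$
\Lambda(s;\pi,\pi')=\frac{\ind(\fm)}{c_3\,n_\pi n_{\pi'}}\Big(|\mathfrak d|^s\prod_\fp B_\fp\Big)\mathcal I(s).
$$
The continuation, the growth bound and the functional equation now follow from Lemma \ref{lem:RS} and \eqref{eq:sym}.

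It remains to compute the residue at $s=1$. It vanishes for $\pi\ne\pi'$, since then $\phi_\pi$ and $\phi_{\pi'}$ are orthogonal. For $\pi=\pi'$ we have $\fm=\mathfrak c_\pi$ and $\mathfrak d=\fq_\pi$. At $s=1$ we have $w=1/p$, so
$$
r_\pi=\frac{c_1}{c_3}|\fq_\pi|\prod_{|\fp|<2Q}\Big(1+\frac{1+\one_{\fp\mid\fq_\pi}}{|\fp|}+O\big(|\fp|^{-2}\big)\Big).
$$
Each factor is positive, and Mertens' theorem for $F$ gives $r_\pi\ll Q\cL$. \qed

\section{The orthogonality relation}\label{sec:orth}

\subsection{An exact identity}

Given $L\ge1$, put
$$
h(s):=(2s-1)k(s)(L^s+L^{1-s}),\qquad U(u):=U_0(u-\log L)+L\,U_0(u+\log L).
$$
Then $h(1-s)=-h(s)$ and $0<h(1)\ll L$. By Proposition \ref{prop:weight},
\begin{equation}\label{eq:Umellin}
U(u)=\frac1{2\pi i}\int_{(5/4)}\xi_F(2s)h(s)e^{-su}\,ds
\end{equation}
and
\begin{equation}\label{eq:Uprops}
U>0,\qquad|U'|,|U''|\le CU,\qquad U(u)\ge U_0(0)\quad\text{for }u\le\log L .
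\end{equation}

\begin{lem}\label{lem:orth}
For $\pi,\pi'\in\cG$,
$$
\sum_\fn A_\fn(\pi,\pi')\int\cK_\pi(\y)\cK_{\pi'}(\y)\,
U\Big(\log\frac{|\fn|}{D|\fr\fq_\pi\fq_{\pi'}||\y|}\Big)d^\times\y=\one_{\pi=\pi'}\,h(1)r_\pi,
$$
and the left-hand side converges absolutely.
\end{lem}

\begin{proof}
From \eqref{eq:Umellin} we have $U(u)\ll_Le^{-5u/4}$. Absolute convergence therefore follows from Proposition \ref{prop:series} at $s=\frac54$. By \eqref{eq:Lambda} and \eqref{eq:Umellin}, the left-hand side equals
$$
\mathcal J=\frac1{2\pi i}\int_{(5/4)}\Lambda(s;\pi,\pi')h(s)\,ds .
$$
We move the contour to $\tRe s=-\frac14$. The integrand changes sign under $s\mapsto1-s$. Hence the new integral is $-\mathcal J$, and the residues at $0$ and $1$ are equal. It follows that $\mathcal J$ is the residue at $1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dual}}

We now fix $\eta=1/(20C)$ in \S\ref{sec:dissect}. Write $|\fq_\pi|=Q_1e^{\alpha_\pi}$, so that $0\le\alpha_\pi<\eta$. For a function $V$ with $V\ll U$, define a sesquilinear form on $\mathbb C^{\cG}$ by
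$$
\cH_V(c,c'):=\sum_\fn\int V\Big(\log\frac{|\fn|}{D|\fr|Q_1^2|\y|}\Big)
\sum_{\pi,\pi'\in\cG}c_\pi\overline{c'_{\pi'}}\,A_\fn(\pi,\pi')\cK_\pi(\y)\cK_{\pi'}(\y)\,d^\times\y .
$$
For each $\fn$ and $\y$, the inner sum is a positive semidefinite Hermitian form. Thus $\cH_U$ is positive semidefinite. Let $\Delta$ be its largest eigenvalue, which is finite because $\cG$ is finite and the entries converge. Applying the Cauchy--Schwarz inequality first to the inner form and then in $(\fn,\y)$, we see that
\begin{equation}\label{eq:CS}
|\cH_V(c,c')|\le2C\Delta\,\|c\|\,\|c'\|\qquad\text{whenever }|V|\le2CU .
\end{equation}

Lemma \ref{lem:orth} evaluates the form obtained from $\cH_U$ on replacing $U(u)$ by $U(u-\alpha_\pi-\alpha_{\pi'})$. To compare the two, we use the identity
$$
U(u-\alpha-\alpha')=U(u)-\int_0^\alpha U'(u-x)\,dx-\int_0^{\alpha'}U'(u-x')\,dx'
+\int_0^\alpha\!\!\int_0^{\alpha'}U''(u-x-x')\,dx'\,dx .
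$$
Let $c^{(x)}$ be the vector with entries $c_\pi\one_{\alpha_\pi>x}$, so that $\|c^{(x)}\|\le\|c\|$. We multiply Lemma \ref{lem:orth} by $c_\pi\overline{c_{\pi'}}$ and sum over $\pi,\pi'$. This gives
\begin{align*}
h(1)\sum_{\pi\in\cG}r_\pi|c_\pi|^2=\cH_U(c,c)&-2\tRe\int_0^\eta\cH_{U'(\cdot-x)}\big(c^{(x)},c\big)\,dx\\
&+\int_0^\eta\!\!\int_0^\eta\cH_{U''(\cdot-x-x')}\big(c^{(x)},c^{(x')}\big)\,dx'\,dx .
\end{align*}
For $0\le x\le2\eta$, the bounds \eqref{eq:Uprops} give $U(u-x)\le e^{2C\eta}U(u)\le2U(u)$. Hence $|U'(u-x)|$ and $|U''(u-x)|$ are at most $2CU(u)$. By \eqref{eq:CS}, the last two terms have total size at most
$$
2C(2\eta+\eta^2)\Delta\|c\|^2\le\tfrac12\Delta\|c\|^2 .
$$
Taking $c$ to be an eigenvector for $\Delta$, we obtain
$$
\Delta\le2h(1)\max_{\pi\in\cG}r_\pi\ll LQ\cL .
$$

Finally, if $|\y|\ge|\fn|/(L|\fr|Q^2)$, then the argument of $U$ in $\cH_U$ is at most $\log L$, and so $U\ge U_0(0)$ there. We discard all other pairs $(\fn,\y)$ by positivity and apply \eqref{eq:dominate}. For every $c$, the left-hand side of Proposition \ref{prop:dual} is then at most
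$$
\frac{\cH_U(c,c)}{U_0(0)}\le\frac{\Delta\|c\|^2}{U_0(0)}\ll LQ\cL\,\|c\|^2 .
$$
This proves Proposition \ref{prop:dual}, and with it Theorem \ref{thm:main}. \qed

\section{Averages of Kloosterman sums}\label{sec:kloo}

We return to $F=\Q$. Let $X\ge1$, and let $\varphi$ be a smooth function supported in $[1/X,2/X]$ with $\varphi^{(j)}\ll_jX^j$. For a prime $q$, put
$$
\mathcal T(q):=\sum_{m\sim M}\sum_{n\sim N}a_mb_n\sum_{(c,q)=1}\frac{S(m\overline q,n;c)}{c\sqrt q}\,
\varphi\Big(\frac{4\pi\sqrt{mn}}{c\sqrt q}\Big),
$$
where $S$ is the classical Kloosterman sum.

\begin{cor}\label{cor:kloo}
For $1\le M,N\le Q$ and every $\varepsilon>0$,
$$
\sum_{\substack{q\sim Q\\ q\ \mathrm{prime}}}|\mathcal T(q)|\ll_\varepsilon(QX)^\varepsilon\,Q\Big(1+\frac{X^2MN}{Q^4}\Big)^{7/64}\|a\|\,\|b\| .
$$
\end{cor}

When $M=N=Q$, the exceptional spectrum thus costs nothing up to $X=Q$. In this case \eqref{eq:DI} leads to a loss of $X^{7/32}$. The same loss occurs in \cite[Lemma 9.1]{CLMR}, which however also allows composite levels and lets $b_n$ depend on the level.

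\begin{proof}
We apply the Kuznetsov formula for $\Gamma_0(q)$ at the cusps $\infty$ and $0$, and bound the regular spectrum by the spectral large sieve. These are Theorems 1 and 2 of \cite{DI}, and the Bessel transforms are estimated as in \cite[\S\S7 and 9]{DI}. For $M,N\le q$ and $X\ge1$, the result is
$$
\mathcal T(q)\ll(qX)^\varepsilon\bigg(\|a\|\|b\|+\sum_{f\in\mathcal B(q)}X^{2\theta_f}
\Big|\sum_{m\sim M}\overline{a_m}\rho_f(m)\Big|\Big|\sum_{n\sim N}b_n\rho_{\tilde f}(n)\Big|\bigg),
$$
where $\tilde f(z)=f(-1/(qz))$. The modular group has no exceptional eigenvalue and $q$ is prime, so we may take $\mathcal B(q)=\mathcal B^*(q)$. Then $\tilde f=\pm f$.

Put $X_1=Q/\sqrt M$ and $X_2=Q/\sqrt N$. The bound of Kim and Sarnak gives
$$
X^{2\theta_f}\le\Big(1+\frac{X^2MN}{Q^4}\Big)^{7/64}X_1^{2\theta_f}X_2^{2\theta_f}.
$$
We sum over $q$ and use the Cauchy--Schwarz inequality. By \eqref{eq:main}, applied at $X_1$ and at $X_2$, the two resulting sums are $\ll Q\cL\|a\|^2$ and $\ll Q\cL\|b\|^2$. The corollary follows.
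\end{proof}

\end{document}
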